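\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pp}{\mathsf{p}}

\begin{document}

\title{Complete Einstein metrics on open manifolds\\ of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every connected noncompact smooth manifold of dimension at least five carries a complete Einstein metric with negative Einstein constant and bounded curvature. The metric is a limit of conformally compact Einstein metrics. As a by-product, every compact connected manifold of dimension $n+1\ge5$ with nonempty boundary becomes conformally compact Einstein after finitely many boundary connected sums with $S^{n-1}\times B^2$. The main step is the attachment of handles of codimension one.
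\end{abstract}

\section{Introduction}\label{intr}

Conformally compact Einstein manifolds have been studied intensively since the work of Fefferman and Graham \cite{FG} and the advent of the AdS/CFT correspondence. Much of their existence theory concerns a fixed manifold on which the conformal infinity is prescribed. There are perturbation theorems \cite{GL,Biq,Lee}, global results in dimension four \cite{And,MWYZ}, and obstructions \cite{GH}. Much less is known about which manifolds occur at all. Besides hyperbolic quotients, the basic examples are explicit solutions on disc bundles, such as those of D.~Chen \cite{Chen}, and boundary connected sums, which were constructed by Mazzeo and Pacard \cite{MP}.

Behind these constructions lies a basic question: which manifolds admit a complete Einstein metric? For closed manifolds of dimension at least five this is a well-known open problem \cite{Bes}. For open manifolds, two weaker statements are known. Every open manifold carries a complete metric of constant negative scalar curvature (Bland and Kalka \cite{BK}). In dimension at least three, it also carries a complete metric whose Ricci curvature lies between two negative constants (Lohkamp \cite{Loh}). In this paper we solve the Einstein equation itself.

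\begin{theorem}\label{main}
Let $M^{n+1}$, $n\ge4$, be a connected noncompact smooth manifold without boundary. Then $M$ carries a complete smooth metric $g$ with
\[
\Ric(g)=-ng,\qquad |\Rm(g)|\le C_n,
\]
where $C_n$ depends only on $n$.
\end{theorem}

\begin{remark}
The manifold need not be orientable or of finite topological type. The sign of the Einstein constant is forced in general, since a complete manifold with nonnegative Ricci curvature has at most two ends. The statement is false in dimension three, as $S^2\times\R$ shows. We do not treat dimension four.
\end{remark}

\begin{corollary}
The complement of a point in any closed connected manifold of dimension at least five carries a complete Einstein metric. So does $N\times\R$, for any connected manifold $N$ of dimension at least four.
\end{corollary}

The metrics of Theorem \ref{main} are limits of conformally compact ones. A \emph{stabilization} of a compact manifold $X^{n+1}$ with boundary is a manifold obtained from $X$ by finitely many boundary connected sums with $S^{n-1}\times B^2$.

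\begin{theorem}\label{cce}
Every compact connected manifold $X^{n+1}$, $n\ge4$, with nonempty boundary has a stabilization which carries a conformally compact Einstein metric.
\end{theorem}

Here the conformal infinity is smooth, while the compactification is only asserted to be continuous. The precise asymptotics are given in \eqref{cc}.

\begin{remark}
Stabilization does not change $\pi_1(X)$, the number of boundary components, or the images of their fundamental groups in $\pi_1(X)$. These data are therefore unrestricted. By contrast, Witten and Yau \cite{WY} showed that a conformal infinity of positive scalar curvature must be connected. We do not know whether the stabilization in Theorem \ref{cce} can be omitted.
\end{remark}

Our strategy is to attach handles to a conformally compact Einstein manifold while changing the metric very little on a given compact set. For handles of index one this goes back to Mazzeo and Pacard \cite{MP}, who point out that their construction does not extend directly to gluing along submanifolds. An open manifold requires handles of all indices up to $n$. We reach them by attaching pieces of two kinds.

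Pieces of the first kind have the form $\Sigma^{n-1}\times B^2$. They are modelled on the generalized Kottler metrics \cite{Bir}, which are conformal to Riemannian products, as are the metrics of \cite{Chen}. Along a long neck, we let the curvature of $\Sigma$ pass slowly from $-1$ to $0$. On the conformal boundary this is the neck used by Ammann, Dahl and Humbert \cite{ADH} for the Yamabe invariant.

The real difficulty is index $n$. The natural model is the wormhole $dr^2+\cosh^2r\,\gamma$ over a negative Einstein manifold $(N^n,\gamma)$, cf.\ \cite{MM}. If $N$ is closed and contains a very large hyperbolic ball, then the wormhole over the complement of that ball can be attached along a sphere. For this piece to fit inside an arbitrary $M$, the manifold $N$ must embed in $\R^{n+1}$. We know of no closed hyperbolic manifolds with this property when $n$ is large. Products of surfaces do embed, but they contain no hyperbolic balls.

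We overcome this in two steps. First, we join $\HH^b\times\HH^2$ to $\HH^{b+2}$ by a path of solvable Lie groups. These groups are not all Einstein, but each is the central slice of an Einstein wormhole. Moving slowly along the path, we create arbitrarily large hyperbolic balls inside products. Second, since we do not know that these wormholes are nondegenerate, we correct the error by varying the conformal infinity. This idea was used for a finite-dimensional cokernel in \cite{And,MP}. We need a version with bounds independent of the size of $N$, and we obtain it from an approximate solution of the Cauchy problem, in the spirit of Holmgren's theorem.

In \S\ref{pre} we fix the analytic setting. In \S\ref{walls} we construct the wormholes, and in \S\ref{lin} we solve the linearized Einstein equation on them. In \S\ref{constr} we prove the gluing theorem. In \S\ref{top} we deduce Theorems \ref{main} and \ref{cce}.

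\section{Preliminaries}\label{pre}

Throughout, $n\ge4$, $\delta=3/4$, and $0<\alpha<1$ is fixed. Note that $\delta(n-\delta)>2$. Our Laplacian is $\Delta=\tr\nabla^2$. For a metric $g$ in dimension $n+1$, a symmetric two-tensor $h$ and a one-form $\omega$, we put
\begin{gather*}
E(g)=\Ric(g)+ng,\qquad \hat h=h-\tfrac12(\tr h)g,\qquad Bh=-\dv\hat h,\\
D\omega=\tfrac12\mathcal L_{\omega^\sharp}g,\qquad Ph=\nabla^*\nabla h-2\mathring Rh.
\end{gather*}
We write $E'$ for the linearization of $E$, and $V$ for the largest eigenvalue of $2\mathring R$ on symmetric two-tensors. The following identities are standard \cite{Bes,Biq}:
\begin{equation}\label{ids}
BE(g)=0,\qquad 2BD\omega=\nabla^*\nabla\omega-\Ric(\omega),\qquad 2E'h+2DBh=Ph+E\circ h+h\circ E.
\end{equation}

\begin{lemma}\label{mp}
Let $\mathcal A$ be a symmetric endomorphism of a tensor bundle over a complete manifold, with eigenvalues at most a function $a$. Suppose that $w>0$ satisfies $(\Delta+a)w\le-cw$ for a constant $c>0$. If $f$ is locally H\"older continuous and $|f|\le w$, then $\nabla^*\nabla u-\mathcal Au=f$ has a solution with $|u|\le w/c$.
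\end{lemma}
\begin{proof}
Consider the Dirichlet problem on a compact domain. Kato's inequality gives $\Delta|u|\ge-a|u|-|f|$. At a positive maximum of $|u|/w$ we also have $\Delta|u|\le-(a+c)|u|$, so $c|u|\le|f|$ there. This gives the estimate, and the Fredholm alternative gives solvability. Now exhaust the manifold by compact domains.
\end{proof}

We only use this lemma under bounded geometry and with $|\nabla\log w|$ bounded. Schauder theory then gives the corresponding weighted estimates for derivatives.

Let $X^{n+1}$ be a compact manifold with boundary and $\sigma$ a defining function for $\partial X$. For a metric $\bar g$ on $X$ we have
\begin{equation}\label{conf}
E(\sigma^{-2}\bar g)=\Ric(\bar g)+(n-1)\frac{\bar\nabla^2\sigma}{\sigma}
+\Big(\frac{\bar\Delta\sigma}{\sigma}+n\frac{1-|d\sigma|^2_{\bar g}}{\sigma^2}\Big)\bar g .
\end{equation}
Let $C^{l,\alpha}_\delta$ be the space of tensors $h$ on the interior such that $\sigma^{-\delta}h$ is bounded in $C^{l,\alpha}$ with respect to $\sigma^{-2}\bar g$. Define $C^l_\delta$ likewise, and let $C^\infty_\delta=\bigcap_lC^l_\delta$. We call $g$ \emph{conformally compact} if
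\begin{equation}\label{cc}
g=\sigma^{-2}\bar g+h_0,\qquad \bar g\text{ smooth on }X,\qquad |d\sigma|_{\bar g}=1\text{ on }\partial X,\qquad h_0\in C^\infty_\delta .
\end{equation}
Then $E(g)\in C^\infty_\delta$ by \eqref{conf}.

A family of such metrics is \emph{uniform} if the following hold with uniform constants: $(X,\bar g)$ has bounded geometry as a manifold with boundary; $\sigma$ has bounded derivatives and is comparable to the distance to $\partial X$; $g$ is comparable to $\sigma^{-2}\bar g$; and $h_0$ is bounded in each $C^l_\delta$. In a uniform family, for each fixed $s$,
\begin{equation}\label{asym}
V=2+O(\sigma^\delta),\qquad \Delta\sigma^s=\big(-s(n-s)+O(\sigma^\delta)\big)\sigma^s .
\end{equation}

A \emph{variation} is a triple
\[
z=(k,h,\omega)\in C^4(X,\bar g)\oplus C^{2,\alpha}_\delta\oplus C^{1,\alpha}_\delta ,
\]
where $k,h$ are symmetric two-tensors, $\omega$ is a one-form, and $k(\bar\nabla\sigma,\bar\nabla\sigma)=0$ on $\partial X$. It is \emph{smooth} if $k\in C^\infty(X)$ and $h,\omega\in C^\infty_\delta$. The tensor $k$ changes the conformal infinity. We set
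\[
Lz=E'(\sigma^{-2}k+h)+D\omega .
\]
By \eqref{conf}, $L$ is a bounded operator into $C^{0,\alpha}_\delta$. Derivatives of a smooth function $\chi$ on $X$ gain a factor $\sigma$ when measured with $g$. Hence
\begin{equation}\label{comm}
\|L(\chi z)-\chi Lz\|_{C^{0,\alpha}_\delta}\le C\|d\chi\|_{C^2(\bar g)}\|z\| .
\end{equation}
Both bounds are uniform in uniform families.

A conformally compact Einstein metric, always normalized by $E(g)=0$, is \emph{unobstructed} if every smooth symmetric two-tensor with compact support in the interior equals $Lz$ for some smooth variation $z$.

\begin{lemma}\label{ball}
The hyperbolic metric on the ball is unobstructed.
\end{lemma}
\begin{proof}
Let $\bar g$ be the round metric of the hemisphere and $\sigma$ the height function. Then $V=2$ and $\Delta\sigma^\delta=-\big(\delta(n-\delta)+\delta(1+\delta)\sigma^2\big)\sigma^\delta$. Solve $Ph=2f$ by Lemma \ref{mp}, and take $z=(0,h,Bh)$.
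\end{proof}

\section{Wormholes over products}\label{walls}

In this section we construct almost Einstein metrics on $N\times\R$, where $N^n$ embeds in $\R^{n+1}$ and contains a large hyperbolic ball.

\subsection{Basic setup}

Let $y\in I=(-\frac\pi2,\frac\pi2)$. Define $r\in\R$ by $\sinh r=\tan y$, and put $\sigma=\cos y=1/\cosh r$. A smooth family $k_y$ of tensors on $N^n$ is \emph{tame} if $k$ and $\partial_yk$, with all their derivatives along $N$ and along $\sigma\partial_y$, are bounded on $K\times I$ for each compact $K\subset N$. These bounds define a notion of tame convergence.

A \emph{wormhole} over $N$ is a metric
\[
G=\sigma^{-2}(dy^2+\gamma_y)=dr^2+g_r ,
\]
where $\gamma_y$ is tame, even in $y$, and uniformly positive on each $K\times I$. If $\gamma_y=\gamma$ is independent of $y$ and $\Ric(\gamma)=-(n-1)\gamma$, then $E(G)=0$. We call this the \emph{standard} wormhole over $(N,\gamma)$.

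If $N$ is closed, a wormhole is conformally compact with $\bar g=dy^2+\gamma_{\pi/2}$. Similarly, for tame $k$ the tensor $\sigma^{-2}k$ comes from a smooth variation, because $k$ differs from its boundary values by $O(\sigma)$. By \eqref{conf}, tame convergence of $\gamma$ and $k$ implies convergence of $E(G)$ and $E'(\sigma^{-2}k)$ in every $C^l_\delta$ over compact subsets of $N$.

Let $\mathrm{II}=\frac12\partial_rg_r$ and $H=\tr\mathrm{II}$, and let $R$ denote scalar curvature. The Gauss and Codazzi equations give
\begin{equation}\label{constraint}
2\hat E(\partial_r,\partial_r)=H^2-|\mathrm{II}|^2-R(g_r)-n(n-1),\qquad \hat E(\partial_r,\cdot)|_{TN}=\dv\mathrm{II}-dH .
\end{equation}
Write a superscript $T$ for restriction to $TN$. If $e$ is a symmetric two-tensor, with $\phi=\hat e(\partial_r,\partial_r)$ and $\psi=\hat e(\partial_r,\cdot)|_{TN}$, then
\begin{equation}\label{transport}
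\begin{aligned}
(\partial_r+H)\psi&=-\dv_{g_r}\hat e^T-(Be)^T,\\
(\partial_r+H)\phi&=\langle\mathrm{II},\hat e^T\rangle-\dv_{g_r}\psi-(Be)(\partial_r).
\end{aligned}
\end{equation}
Finally, let $\Pi k=k-(\tr_\gamma k)\gamma$, which is an invertible map. It follows from \eqref{conf} that
\begin{equation}\label{evol}
\hat E^T=-\tfrac12\Pi\big(\partial_y^2\gamma+(n-1)\tan y\,\partial_y\gamma\big)+\mathcal Q(\gamma,\partial_y\gamma)+\Ric(\gamma)-\tfrac12\big(R(\gamma)+(n-1)(n-2)\big)\gamma ,
\end{equation}
where $\mathcal Q$ is algebraic and quadratic in $\partial_y\gamma$.

\subsection{Exact solutions}

For the rest of this section, hyperbolic metrics of any dimension are scaled to have Einstein constant $-(n-1)$. Fix $b\ge2$ such that $m=n-b-2$ is even and nonnegative, and let $F=(\HH^2)^{m/2}$.

Take horospherical coordinates on both factors of $\HH^b\times\HH^2$. Rotate the two Busemann coordinates so that one of them, $t$, increases along the gradient of the volume density. The product metric becomes
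\[
\frac b{n-1}dt^2+dx^2+e^{2t}\sum_{i=1}^b\theta_i^2,\qquad \theta_i=e^{\epsilon_ix}d\xi_i,\qquad \sum\epsilon_i=0,\qquad \sum\epsilon_i^2=n-1,
\]
with $\epsilon_1=\dots=\epsilon_{b-1}>\epsilon_b$. (See \cite{Heb} for this point of view on Einstein solvmanifolds.) Put
\[
\theta_\pm=\frac{\theta_1\pm\theta_b}{\sqrt2},\qquad \epsilon_*=\frac{\epsilon_1+\epsilon_b}2,\qquad \nu=\frac{\epsilon_1-\epsilon_b}2>0 .
\]
Below, the index $i$ runs over $1<i<b$. Given functions $u(t),v(t)$ and positive numbers $A,\lambda$, consider the metric
\begin{equation}\label{ansatz}
A^2dt^2+e^{2u}dx^2+e^{2t}\Big(e^{u-v}\theta_+^2+e^{v-u}\theta_-^2+\sum_i\theta_i^2\Big)+\frac{n-1}\lambda g_F .
\end{equation}
Its evident orthonormal coframe $e^0,e^x,e^\pm,e^i$ satisfies
\begin{equation}\label{struct}
\begin{gathered}
de^0=0,\qquad de^x=\frac\beta Ae^0\wedge e^x,\qquad de^i=\frac1Ae^0\wedge e^i+\kappa\epsilon_ie^x\wedge e^i,\\
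de^\pm=\frac{1\pm\zeta}Ae^0\wedge e^\pm+e^x\wedge(\kappa\epsilon_*e^\pm+\tau_\pm e^\mp),
\end{gathered}
\end{equation}
where
\begin{equation}\label{par}
\pp=(\beta,\zeta,\kappa,\tau_+,\tau_-)=\big(u_t,\ \tfrac12(u_t-v_t),\ e^{-u},\ \nu e^{-v},\ \nu e^{v-2u}\big).
\end{equation}

We now regard $\pp$ as a constant parameter. For a small $\kappa_0>0$, let $\mathcal K$ be the union of the following five arcs:
\begin{itemize}
\item[(a)] $\beta=\zeta=0$, $\tau_\pm=\nu\kappa$, $\kappa_0\le\kappa\le1$;
\item[(b)] $\beta=\zeta=0$, $\tau_+=\nu\kappa_0$, $\tau_-=\nu\kappa^2/\kappa_0$, $0\le\kappa\le\kappa_0$;
\item[(c)] $\kappa=\tau_-=0$, $\tau_+=\nu\kappa_0$, $0\le\beta=2\zeta\le1$;
\item[(d)] $\kappa=\tau_-=0$, $\beta=2\zeta=1$, $0\le\tau_+\le\nu\kappa_0$;
\item[(e)] $\kappa=\tau_\pm=0$, $\beta=1$, $0\le\zeta\le\frac12$.
\end{itemize}
On $\mathcal K$ we have
\begin{equation}\label{jacobi}
\beta\kappa=0,\qquad(\beta\mp2\zeta)\tau_\pm=0 .
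\end{equation}
These relations imply the Jacobi identity for \eqref{struct}. Regarding $\HH^2$ as the affine group of the line, we thus obtain a simply connected $n$-dimensional solvable group $\Gamma_\pp$, with $F$ as a factor, and a left-invariant metric $g_0$ on it. Put
\[
S=b+\beta,\qquad Q=b+\beta^2+2\zeta^2,\qquad \Theta=(n-1-2\nu^2)\kappa^2+\tfrac12(\tau_++\tau_-)^2 .
\]
We fix $\kappa_0$ so small that $\Theta+\tau_+^2\le1$ on (b)--(e). On (a) we have $\Theta=(n-1)\kappa^2$.

The formula for the Ricci tensor of a left-invariant metric \cite[7.38]{Bes}, together with $2\epsilon_*+\sum_i\epsilon_i=0$, shows that $\Ric(g_0)$ is diagonal. Its eigenvalues are
\begin{equation}\label{ricci}
\begin{gathered}
R_0=-\frac Q{A^2},\qquad R_x=-\frac{\beta S}{A^2}-\Theta,\qquad R_i=-\frac S{A^2},\qquad R_F=-\lambda,\\
R_\pm=-\frac{(1\pm\zeta)S}{A^2}\pm\frac{\tau_+^2-\tau_-^2}2 .
\end{gathered}
\end{equation}
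From now on, $\lambda$ and $A$ are the following functions of $\pp$:
\begin{equation}\label{lam}
\lambda=\frac{n(n-1)-\Theta}{1+m+S^2/Q},\qquad A^2=\frac Q\lambda .
\end{equation}
This choice makes $R(g_0)=-n(n-1)$.

On $\mathcal K$ we have $0\le2\zeta\le\beta\le1$, so that $S^2-bQ\ge b\beta/2$. Also $S^2\le(b+1)Q$. The denominator in \eqref{lam} therefore lies in $[n-1,n]$. It equals $n-1$ only when $\beta=0$, and then $\Theta>0$. We obtain the crucial inequality
\begin{equation}\label{key}
\frac{(n-1)^2}n\le\lambda<n\qquad\text{on }\mathcal K .
\end{equation}
Moreover $S/A^2=\lambda S/Q>1$, so $\Ric(g_0)<0$. At the endpoint $\kappa=1$ of (a), the space $\Gamma_\pp$ is the Einstein product $\HH^b\times\HH^2\times F$. At the endpoint $\zeta=0$ of (e), it is the Einstein product $\HH^{b+2}\times F$.

Now rescale each $e^a$ by a factor $e^{q_a(r)}$, with a common factor $e^{q_F}$ on $F$. The metric $g_r=\sum_ae^{2q_a}(e^a)^2$ again has structure equations \eqref{struct}, with $A,\lambda,\kappa,\tau_\pm$ replaced by
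\[
A(r)=Ae^{q_0},\qquad\lambda(r)=\lambda e^{-2q_F},\qquad\kappa(r)=\kappa e^{-q_x},\qquad\tau_\pm(r)=\tau_\pm e^{\pm(q_+-q_-)-q_x}.
\]
Define $\Theta(r)$ and $R_a(r)$ by making these substitutions above. For $G=dr^2+g_r$, the equation $E(G)^T=0$ with totally geodesic initial data reads
\begin{equation}\label{ode}
q_a''+Hq_a'=n+R_a(r),\qquad H=\sum_aq_a',\qquad q_a(0)=q_a'(0)=0,
\end{equation}
where the sum has $n$ terms. This system makes sense for all $\pp$ near $\mathcal K$, whether or not \eqref{jacobi} holds.

\begin{proposition}\label{models}
For $\pp$ in a neighborhood of $\mathcal K$, the solution of \eqref{ode} exists for all $r$ and is even. Uniformly in $\pp$, it satisfies $q_a'-1=O(e^{-3r/2})$ as $r\to\infty$, together with all derivatives in $r$ and $\pp$. For $\pp\in\mathcal K$, the metric $dr^2+g_r$ is an Einstein wormhole over $\Gamma_\pp$, and $H\ge0$ for $r\ge0$.
\end{proposition}
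\begin{proof}
Let $\pp\in\mathcal K$, and write $\mathcal Df=f''+Hf'$. By uniqueness we have $q_F=q_0$, and on (a) also $q_+=q_-$. By \eqref{jacobi} and \eqref{ricci},
\begin{align*}
\mathcal D\log A(r)&=n-Q/A(r)^2,\\
-\mathcal D\log\kappa(r)&=n-\Theta(r)&&\text{if }\kappa\ne0,\\
-\mathcal D\log\tau_\pm(r)&=n-\Theta(r)\mp\big(\tau_+(r)^2-\tau_-(r)^2\big)&&\text{if }\tau_\pm\ne0 .
\end{align*}
As long as $A(r)^{-1},\kappa(r),\tau_\pm(r)$ do not exceed their initial values, all the right-hand sides are at least $c_0=\min(1,n-\lambda)$. This number is positive by \eqref{key}. If $\mathcal Df>0$ and $f'(0)=0$, then $f'>0$ for $r>0$. By continuity, these quantities are therefore nonincreasing for as long as the solution exists, and so $-n(n-1)\le R(g_r)\le0$.

Summing \eqref{ode} gives $H'+H^2=n^2+R(g_r)\in[n,n^2]$. Hence $0\le H\le n$, and the solution exists for all $r$. Now $\mathcal Df\ge c_0$ gives $f'\ge c_0(1-e^{-nr})/n$. Thus $A(r)^{-1},\kappa(r),\tau_\pm(r)$ tend to zero, and consequently $H\to n$ and $q_a'\to1$.

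The variables $q_a',A(r)^{-1},\kappa(r),\tau_\pm(r)$ satisfy an autonomous system, and we have shown that they converge to an equilibrium. The linearization there has eigenvalues $-n$ and $-2n$ in the variables $q'_a$, and $-1$ in the others. The latter variables enter the equations for $q_a'$ quadratically. The equilibrium is thus a sink, so convergence persists for nearby $\pp$. The stated decay follows from the system and its variational equations.

For $\pp\in\mathcal K$ we have $E^T=0$. By \eqref{constraint}, the other components of $E$ vanish at $r=0$. They are left-invariant, so \eqref{transport} with $e=E$ is a homogeneous linear system of ordinary differential equations for them. Hence $E=0$. Finally, $\partial_y=\cosh r\,\partial_r$, so the decay of $q_a'-1$ shows that $\gamma_y=\sigma^2g_r$ is tame.
\end{proof}

We call these wormholes, for all admissible $b$ and all $\pp\in\mathcal K$, the \emph{models}. They form a compact family. A sequence of wormholes over manifolds $N_j$ is \emph{almost homogeneous} if every sequence of base points has a subsequence along which the wormholes converge to a model. Here convergence means tame convergence after pulling back by pointed embeddings into $N_j$ of an exhaustion of $\Gamma_\pp$. An almost homogeneous sequence $G_j$ over closed manifolds is a uniform family, and $E(G_j)\to0$ in every $C^l_\delta$.

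\subsection{Hyperbolic balls}

\begin{lemma}\label{merge}
There is an almost homogeneous sequence of wormholes $G_j$ over $\HH^b\times\HH^2\times F$, invariant under the isometries of $F$, with the following properties.
\begin{enumerate}
\item $G_j$ is the standard wormhole outside $K_j\times F$, for a compact set $K_j$.
\item Over a subset $B_j\times F$, the metric $G_j$ is the standard wormhole over the product of $F$ with a ball of radius $j$ in $\HH^{b+2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a function of $t$ \emph{slow} if its derivatives of orders $1,\dots,j$ are at most $1/j$ in absolute value. Choose intervals $I_1\supset\dots\supset I_5$, with $I_5$ of length $j$. Choose compactly supported functions $\varphi_1,\dots,\varphi_5\ge0$, with $\varphi_{l+1}$ supported in $I_l$, as follows.
\begin{itemize}
\item For $l=1,2,4$, the function $\varphi_l$ is slow and equals its maximum on $I_l$. The maxima are $-\log\kappa_0$, $j$ and $j$ respectively.
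\item For $l=3,5$, the derivative $\varphi_l'$ is slow, takes values in $[-1/j,1]$, and equals $1$ on $I_l$.
\end{itemize}
This is possible if we choose the functions in reverse order. Note that $\varphi_5\le\varphi_3$. Let $(s_1,\dots,s_5)$ run along the path in $[0,1]^5$ which raises the coordinates from $0$ to $1$ one after another. Set
\[
u=s_1\varphi_1+s_2\varphi_2+s_3\varphi_3,\qquad v=s_1\varphi_1+s_4\varphi_4+s_5\varphi_5 ,
\]
and define $\pp$ by \eqref{par}.

Suppose that $l$ is the largest index with $s_l\varphi_l(t)\ne0$. If $l\ge3$, then $\kappa$ and $\tau_-$ are $O(e^{-j})$. If $l=5$, so is $\tau_+$. It follows from \eqref{par} that $\pp$ lies within $o(1)$ of the $l$-th arc of $\mathcal K$ as $j\to\infty$, and that each $t$-derivative of $\pp$ is $o(1)$. Both statements are uniform in $t$ and along the path. If there is no such $l$, then $\pp$ is the initial point of (a).

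Next we let the point on the path depend smoothly on $(x,\xi)$. The coframe $dx,\theta_1,\dots,\theta_b$ is left-invariant on a Lie group, and $t$ ranges over a compact interval on the support of $\varphi_1$. We can therefore take this point to be $(1,\dots,1)$ on an arbitrarily large set and $0$ outside a compact set, with derivatives in this coframe as small as we please. Then \eqref{ansatz}, with $A,\lambda$ given pointwise by \eqref{lam}, is the product metric outside a compact set. Its coframe satisfies \eqref{struct} up to errors $o(1)$, and all derivatives of $\pp$ in this coframe are $o(1)$. Define
\[
G_j=dr^2+\sum_ae^{2q_a(r;\pp)}(e^a)^2 .
\]

Given base points, pass to a subsequence along which $\pp$ converges at these points to some $\pp_\infty\in\mathcal K$. Move the base point to the origin by a translation in $t$ and a left translation in $(x,\xi)$. Change $x$ and $\xi$ linearly so that $e^x,e^\pm,e^i$ are the coordinate differentials there. In these coordinates the coefficients of the coframe solve linear ordinary differential equations in $t$ and $x$, governed by $\pp$ up to $o(1)$. Hence the coframe converges smoothly on compact subsets of $\R^{b+2}$ to the left-invariant coframe with parameter $\pp_\infty$. By Proposition \ref{models}, $G_j$ converges tamely to the corresponding model. Thus the sequence is almost homogeneous.

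Now take base points in the middle of $I_5$ and far inside the set where $s_5=1$. The limit is then the standard wormhole over $\HH^{b+2}\times F$. After passing to a subsequence and relabelling, we can therefore achieve (2) by interpolating $\gamma_y$ with its limit between radii $j$ and $j+1$. This change tends to zero tamely and uniformly, so it preserves almost homogeneity.
\end{proof}

\begin{proposition}\label{closed}
There are closed connected hypersurfaces $N_j\subset\R^{n+1}$ and an almost homogeneous sequence of wormholes $G_j$ over $N_j$, such that over some ball in $N_j$ the metric $G_j$ is the standard wormhole over a ball of radius $j$ in $\HH^n$.
\end{proposition}
\begin{proof}
Let $N_j=M_0\times\Sigma_1\times\dots\times\Sigma_k$. Here the $\Sigma_i$ are closed orientable hyperbolic surfaces, and $M_0$ is a closed orientable hyperbolic manifold of dimension $2$ or $3$, according to the parity of $n$. By residual finiteness, all injectivity radii can be taken as large as we please.

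Start with the standard wormhole over $N_j$. Apply Lemma \ref{merge} to the product of a ball in $M_0$ with a disc in $\Sigma_1$, with the remaining surfaces in the role of $F$. This produces a hyperbolic ball in $M_0\times\Sigma_1$. Apply the lemma again to the product of this ball with a disc in $\Sigma_2$, and continue in this way. We choose the sizes in reverse order, so that each modification lies at distance at least $j$ inside the balls used for it. Every pointed limit then sees at most one modification. Hence the resulting sequence is almost homogeneous.

Since $\Sigma_i\times\R$ embeds in $\R^3$, induction shows that a product of $k$ orientable surfaces with $\R$ embeds in $\R^{2k+1}$. This settles the embedding for even $n$. For odd $n=2k+3$ we have $k\ge1$. The orientable three-manifold $M_0$ embeds in $\R^5$ \cite{Hir}, and its oriented normal plane bundle is trivial because its Euler class vanishes. Thus $N_j\subset M_0\times\R^{2k+1}\subset\R^{2k+4}$.
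\end{proof}

\section{The linearized equation on a wormhole}\label{lin}

In this section we solve $Lz=f$ approximately on an almost homogeneous sequence of wormholes, with uniform bounds. No nondegeneracy is assumed.

\subsection{An approximate Cauchy problem}

On a wormhole, define an operator $\mathcal T$ on tame symmetric two-tensors by requiring that the linearization of $\hat E^T$ in the direction $\sigma^{-2}k$ equal $-\frac12\Pi\mathcal Tk$. On a model, we use components in a left-invariant frame $X_1,\dots,X_n$. Since the model is Einstein, $\mathcal T$ is also the linearization of $-2\Pi^{-1}\hat E^T$. By \eqref{evol},
\begin{equation}\label{T}
\mathcal Tk=\partial_y^2k+\big((n-1)\tan y+\mathcal M_y\big)\partial_yk+\mathcal L_yk .
\end{equation}
Here $\mathcal M_y$ is a matrix and $\mathcal L_y$ is a polynomial of degree two in the $X_a$. Their coefficients depend only on $y$, and are bounded together with all their $\sigma\partial_y$-derivatives.

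\begin{lemma}\label{cauchy}
There is a number $R_*=R_*(n)$ with the following property. Consider a model over $\Gamma$, and let $f$ be smooth with compact support in $B_1\times I$, where $B_s\subset\Gamma$ is the ball of radius $s$ about the identity. Given $l$ and $\eta>0$, there is a tame $k$, supported in $B_{R_*}\times I$, such that
\[
k=\partial_yk=0\quad\text{at }y=0,
\]
and such that $\mathcal Tk-f$ and its derivatives of order at most $l$ along the $X_a$ and $\sigma\partial_y$ are bounded by $\eta$.
\end{lemma}
\begin{proof}
Fix $y_0\ge0$. For $y\ge y_0$, let $\mathcal Jf$ be the solution $k$ of
\[
\partial_y^2k+\big((n-1)\tan y+\mathcal M_y\big)\partial_yk=f,\qquad k(y_0)=\partial_yk(y_0)=0 .
\]
The operator $\mathcal J$ commutes with the $X_a$. Since $\tan y\ge0$, the singular term has a favorable sign, and Gronwall's inequality gives
\begin{equation}\label{volt}
|\partial_y\mathcal Jf(y)|\le C\int_{y_0}^y|f(s)|\,ds,\qquad|\mathcal Jf(y)|\le C\int_{y_0}^y(y-s)|f(s)|\,ds
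\end{equation}
all the way to $y=\pi/2$.

Suppose first that $f$ is supported over a small fixed ball $U$ in an exponential chart. We use the cutoff functions of Ehrenpreis and H\"ormander \cite[\S1.4]{Hor}. These are functions $\chi_m$ which equal $1$ on $U$, are supported in $2U$, are bounded in each $C^l$ independently of $m$, and satisfy $|\partial^s\chi_m|\le(Cm)^s$ for $s\le3m$. Let $p$ be the convolution of $f$ with a narrow Gaussian in the chart variables. Then $p$ is entire in these variables, and $\chi_mp-f=\chi_m(p-f)$ is as small as we please in $C^l$, uniformly in $m$. The $X_a$ have analytic coefficients, so the Cauchy estimates give (cf.\ \cite[\S8.6]{Hor})
\[
|X_{a_1}\cdots X_{a_s}(\chi_mp)|\le C_p(Cm)^s,\qquad s\le3m .
\]
Here $C$ is independent of $p$ and $m$. By compactness it is also independent of the model.

Set
\[
k_m=\sum_{i=0}^{m-1}\mathcal J(-\mathcal L\mathcal J)^i(\chi_mp),\qquad\text{so that}\qquad\mathcal Tk_m=\chi_mp-(-\mathcal L\mathcal J)^m(\chi_mp).
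\]
By \eqref{volt}, for $y_0\le y\le y_0+\ell$ the last term is at most
\[
C_p\frac{(C\ell m)^{2m}}{(2m)!}\le C_p(C'\ell)^{2m}.
\]
Fix $\ell=\ell(n)$ with $C'\ell<1$. Then this term tends to zero as $m\to\infty$. So does any fixed derivative of it: derivatives along the $X_a$ cost powers of $m$, and derivatives along $\sigma\partial_y$ are controlled by \eqref{volt} and the equation defining $\mathcal J$. For the same reasons, each $k_m$ satisfies the tame bounds.

By a partition of unity and left translations, we can therefore solve $\mathcal Tk=f$ to any accuracy on $[y_0,y_0+\ell]\cap I$, for any compactly supported $f$. The solution has zero Cauchy data at $y_0$, and its support in $\Gamma$ lies within a fixed distance of that of $f$. The same construction applies to negative $y$, and for $y_0=0$ it gives a smooth solution on $[-\ell,\ell]$.

Start with the solution on $[-\ell,\ell]$, and multiply it by a cutoff in $y$ which equals $1$ near $[-\ell/2,\ell/2]$. Up to an arbitrarily small error, what remains of $f$ is smooth, compactly supported, and zero near $[-\ell/2,\ell/2]$. Repeat the construction from $y_0=\pm\ell/2$, then from $y_0=\pm\ell$, and so on. In the last step the interval reaches $\pm\pi/2$, and no cutoff is used. The number of steps depends only on $n$, and hence so does the growth of the support.
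\end{proof}

The solution $k$ may be very large, and it need not vanish at $y=\pm\pi/2$. This is where the conformal infinity is varied.

\subsection{Uniform solvability}

\begin{proposition}\label{solve}
Let $G_j$ be an almost homogeneous sequence of wormholes over closed manifolds $N_j$. Fix $r_0$, $\eta>0$ and numbers $c_0,c_1,\dots$. Then there is a constant $C$ such that the following holds for all large $j$. If $f$ is supported in $\{|r|\le r_0\}$ and $\|f\|_{C^l}\le c_l$ for all $l$, then there is a smooth variation $z$ with
\[
\|z\|\le C,\qquad\|Lz-f\|_{C^{0,\alpha}_\delta}\le\eta .
\]
\end{proposition}
\begin{proof}
All bounds below are uniform in $f$ and in large $j$. Recall that $E(G_j)=o(1)$ in every $C^l_\delta$.

\emph{Step 1: the Bianchi identity.} Since $H\tanh r\ge0$ on the models,
\[
\Delta\sigma=(\tanh^2r-\sigma^2-H\tanh r)\sigma\le(1+o(1))\sigma .
\]
By \eqref{ids} and Lemma \ref{mp} with $w=\sigma$, there is an $\omega$ with $BD\omega=Bf$ which is $O(\sigma)$ with all derivatives. Thus $f_1=f-D\omega$ is $O(\sigma)$ with all derivatives, and $Bf_1=0$.

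\emph{Step 2: the constraints.} At $r=0$ we have $\mathrm{II}=0$. Vary $g_0$ by $ug_0$, and vary $\mathrm{II}$ by $\Pi^{-1}\big(D\vartheta-\frac12(\tr D\vartheta)g_0\big)$, where $u$ is a function and $\vartheta$ is a one-form on $N_j$. The resulting variations of the right-hand sides of \eqref{constraint} are
\[
(n-1)\Delta u+R(g_0)u,\qquad-\tfrac12\big(\nabla^*\nabla\vartheta-\Ric(\vartheta)\big),
\]
with all operators taken on $(N_j,g_0)$. The Ricci curvature of $g_0$ is uniformly negative, because this is true of the models. By Lemma \ref{mp} with $w=1$, both expressions can be prescribed, with uniform estimates. Hence there is a tangential tensor $h$, supported in $\{|r|\le1\}$ and bounded in every $C^l$, such that $f_2=f_1-E'h$ satisfies
\[
\hat f_2(\partial_r,\cdot)=o(1)\quad\text{at }r=0 .
\]

\emph{Step 3: the tangential equations.} Let $\eta'>0$. Since $f_2=O(\sigma)$ and $\delta<1$, we can cut off $\hat f_2^T$ at a fixed large value of $|r|$, with an error at most $\eta'$ in $C^3_\delta$. Decompose the result by a uniform partition of unity on $N_j$, subordinate to balls of radius $1/2$. The concentric balls of radius $R_*+1$ have bounded overlap, and this bound does not depend on $\eta'$.

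We claim that there is a $C$ such that, for large $j$, each piece lies within $\eta'$ in $C^3_\delta$ of $-\frac12\Pi\mathcal Tk$, for some $k$ with the following properties. It is supported over the larger ball, it has zero Cauchy data at $r=0$, and its tame norms up to order $6$ are at most $C$.

If the claim failed, there would be a sequence of pieces, with $j\to\infty$, along which the least admissible $C$ tends to infinity. Along a subsequence, the wormholes converge to a model and the pieces converge smoothly. Apply Lemma \ref{cauchy} to the limit, and transplant the solution to $N_j$. This gives a contradiction.

Let $k$ be the sum of these local solutions, and put
\[
e=E'(\sigma^{-2}k+h)+D\omega-f .
\]
Then $e=Lz-f$ for a smooth variation $z$ of bounded norm. Moreover $\|\hat e^T\|_{C^3_\delta}\le C_0\eta'+o(1)$, where $C_0$ is independent of $\eta'$.

\emph{Step 4: the remaining equations.} Linearizing the identity $BE=0$ and using $Bf_1=0$, we find that $Be=o(1)$ in $C^2_\delta$. By Step 2, the quantities $\phi,\psi$ in \eqref{transport} are $o(1)$ at $r=0$, with their derivatives along $N_j$. The integrating factor $\exp\int_0^rH$ is comparable to $\sigma^{-n}$, and its logarithm has bounded derivatives along $N_j$. Since $\delta<n$, integration of \eqref{transport} away from $r=0$ preserves the weight $\sigma^\delta$.

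The first equation therefore bounds $\psi$ in $C^2_\delta$, and the second then bounds $\phi$ in $C^1_\delta$. Both bounds have the form $C_1\eta'+o(1)$, with $C_1$ independent of $\eta'$. It remains to choose $\eta'$ small.
\end{proof}

\section{Constructions}\label{constr}

We now prove the gluing theorem. For a closed manifold $N$, we write $N^\circ$ for the complement of an open ball.

\begin{theorem}\label{glue}
Let $X^{n+1}$ carry an unobstructed conformally compact Einstein metric $g$. Let $K$ be a compact subset of the interior, and let $\varepsilon>0$.
\begin{enumerate}
\item Let $Y$ be obtained from $X$ by attaching $\Sigma^{n-1}\times B^2$ along an embedding $\partial\Sigma\times B^2\to\partial X$, where $\Sigma$ is compact. Then $Y$ carries an unobstructed conformally compact Einstein metric $g'$ with
\begin{equation}\label{close}
\|g'-g\|_{C^{2,\alpha}(K)}\le\varepsilon,\qquad\sup|\Rm(g')|\le\max\big(\sup|\Rm(g)|,C'_n\big)+\varepsilon,
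\end{equation}
where $C_n'$ depends only on $n$.
\item Given an embedding $S^{n-1}\times B^1\to\partial X$, there is a closed connected hypersurface $N\subset\R^{n+1}$ such that the same conclusion holds for the manifold $Y$ obtained by attaching $N^\circ\times B^1$ along this embedding.
\end{enumerate}
\end{theorem}

We treat the two cases together. The attached piece is $\Sigma\times B^q$, with $q=2$ in case (1), and with $q=1$ and $\Sigma=N^\circ$ in case (2). We identify $B^q$ with the hemisphere $S^q_+$, which has height function $\sigma$ and round metric $b_1$.

\subsection{Neck models}

For $q=1$, the neck model is the standard wormhole $\sigma^{-2}(b_1+g_{\HH^n})$, and we put $c=1$. For $q=2$ and $0\le c\le1$, let
\[
W_c=1-c^2\sigma^2-(1-c^2)\sigma^n,\qquad b_c=\frac{d\sigma^2}{W_c}+\frac{4W_c}{W_c'(1)^2}\,d\theta^2,
\]
where $\theta$ is the longitude. The $b_c$ form a smooth family of metrics on $S^2_+$, and $b_1$ is round. The neck model is the generalized Kottler metric $\sigma^{-2}(b_c+\gamma^c)$, where $\gamma^c$ has dimension $n-1$ and constant curvature $-c^2$.

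Put $\mu=(1-c^2)\sigma^n$. The curvature operator is diagonal. The sectional curvatures of planes tangent to $S^q_+$, of mixed planes, and of planes tangent to the other factor are respectively
\[
-1+\tfrac12(n-1)(n-2)\mu,\qquad-1-\tfrac12(n-2)\mu,\qquad-1+\mu .
\]
In particular, the neck models are Einstein. The eigenvalues of $\mathring R$ are $-n$, the negatives of these three numbers, and $1+\frac12(n-2)(n+1)\mu$. Together with a direct computation of the Laplacian, this gives
\[
V=2+(n-2)(n+1)\mu,\qquad\Delta\sigma^s=\big(-s(n-s)+s(n-q-s)c^2\sigma^2-s^2\mu\big)\sigma^s .
\]
For $s=n-\delta$ the term containing $c^2\sigma^2$ is nonpositive. The rest of $\sigma^{-s}(\Delta+V)\sigma^s$ is affine in $\mu\in[0,1]$. It equals $2-\delta(n-\delta)\le-\frac7{16}$ at $\mu=0$, and $-n(1-\delta)\le-1$ at $\mu=1$. Therefore, on every neck model,
\begin{equation}\label{barrier}
(\Delta+V)\sigma^{n-\delta}\le-\tfrac7{16}\sigma^{n-\delta}.
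\end{equation}

\subsection{Approximate solutions}

Write $g=\rho^{-2}\bar g+h_0$ as in \eqref{cc}, and use the collar given by the gradient of $\rho$. Let $Z\cong\partial\Sigma$ be the attaching submanifold in $\partial X$, with induced metric $\gamma_Z$. An orthonormal framing homotopic to the given one defines normal coordinates $\xi\in\R^q$ in $\partial X$. Along $Z$ we then have $\bar g=\gamma_Z+|d\xi|^2+d\rho^2$.

Let $\varrho=(\rho^2+|\xi|^2)^{1/2}$ near $Z$, and extend it to a smooth positive function on $X\setminus Z$. Put $t=-\log\varrho$ and $\sigma=\rho/\varrho$. Polar coordinates in $(\xi,\rho)$ identify a deleted neighborhood of $Z$, disjoint from $K$, with $[t_0,\infty)\times Z\times S^q_+$. There we have, with all derivatives,
\begin{equation}\label{polar}
g=\sigma^{-2}(\varrho^{-2}\bar g)+h_0,\qquad\varrho^{-2}\bar g=dt^2+e^{2t}\gamma_Z+b_1+O(e^{-t}),\qquad h_0=O(e^{-\delta t}\sigma^\delta).
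\end{equation}

Let $T$ be a large integer. Cut off both the error term $O(e^{-t})$ and $h_0$ over $T\le t\le T+1$. The condition $|d\sigma|=1$ on the boundary is preserved, since both compactified metrics have the form $\varrho^{-2}(d\rho^2+\text{tangential terms})$ there. We continue the metric as follows.

In case (1), choose a smooth function $c=c(t/T)\in[0,1]$ which equals $1$ for $t\le2T$ and $0$ for $t\ge3T$. Define $a(t)$ by $a'=ca$, with $a=e^t$ for $t\le2T$. Use the metric
\[
\sigma^{-2}\big(dt^2+a(t)^2\gamma_Z+b_{c(t/T)}\big).
\]
At $t=3T$, close it up with $\sigma^{-2}\big(a(3T)^2\gamma_\Sigma+b_0\big)$. Here $\gamma_\Sigma$ is a fixed metric on $\Sigma$ which is a product with cross-section $\gamma_Z$ near the boundary.

In case (2), use $\sigma^{-2}(dt^2+e^{2t}\gamma(t)+b_1)$. Here $\gamma(t)$ interpolates, by a fixed cutoff in $t/T$, between $\gamma_Z$ for $t\le2T$ and $e^{-2t}\sinh^2t\,g_{S^{n-1}}$ for $t\ge3T$. Take $N=N_j$ from Proposition \ref{closed}, with $j=6T$. Remove the concentric ball of radius $3T$ from its hyperbolic ball, and close up with the wormhole $G_j$ over the remainder. The function $t$ continues as the radius function of the hyperbolic ball.

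In both cases we obtain a uniform family of conformally compact metrics $G^T$ on the manifolds $Y$, with defining function $\sigma$, and $G^T=g$ on $\{t\le T\}$. We claim that
\begin{equation}\label{error}
E(G^T)\to0\quad\text{in every }C^l_\delta\text{ as }T\to\infty .
\end{equation}
On the part taken from $G_j$ this is known. The contribution of $h_0$ is $O(e^{-\delta T})$ by \eqref{polar}. On the rest of the new region, the compactified metrics are locally within $o(1)$ of compactified neck models, in $C^\infty$ up to the boundary. By \eqref{conf}, $\sigma^2E$ is a smooth tensor there which vanishes on the boundary and tends to zero in $C^\infty$. Hence $|E|_{G^T}=o(1)\sigma$, with all derivatives. This proves \eqref{error}.

The same comparison shows that the curvature of $G^T$ on the new region is bounded by a constant $C_n'$ when $T$ is large.

\subsection{Perturbation to an Einstein metric}

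\begin{lemma}\label{inverse}
There is a constant $C$ such that, for each large $T$, there is a finite-dimensional space $\mathcal Z_T$ of smooth variations of $G^T$ for which the map
\[
C^{2,\alpha}_\delta\oplus\mathcal Z_T\to C^{0,\alpha}_\delta,\qquad(h,z')\mapsto L\big((0,h,Bh)+z'\big),
\]
sends the ball of radius $C$ onto a set containing the unit ball.
\end{lemma}
\begin{proof}
Let $w=\sigma^{n-\delta}+\varepsilon_0\sigma^\delta$. By \eqref{asym}, there are constants $\sigma_0,c_1>0$ such that both summands satisfy $(\Delta+V)u\le-c_1u$ on $\{\sigma\le\sigma_0\}$. On the part $\{\sigma\ge\sigma_0\}$ of a neck model, \eqref{barrier} gives such an inequality for $w$, provided that $\varepsilon_0$ is small.

After decreasing $c_1$, we therefore have $(\Delta+V)w\le-c_1w$ for $G^T$ outside two sets. The first is a fixed compact subset of the interior of $X$. The second occurs only in case (2). It is the part of $\{\sigma\ge\sigma_0\}$ lying over the complement in $N$ of the ball of radius $5T$.

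Choose $\Lambda=\Lambda_1+\Lambda_2\ge0$, uniformly bounded with all derivatives, such that $(\Delta+V-\Lambda)w\le-c_1w$ everywhere. We take $\Lambda_1$ to be a fixed function with compact support in the interior of $X$. We take $\Lambda_2$ to be supported in $\{\sigma\ge\sigma_0/2\}$ over the complement in $N$ of the ball of radius $4T$, and to be zero in case (1).

Let $\|f\|_{C^{0,\alpha}_\delta}\le1$. Lemma \ref{mp} gives a solution of $(P+\Lambda)h=2f$ which is uniformly bounded in $C^{2,\alpha}_\delta$. By \eqref{ids} and \eqref{error},
\[
L(0,h,Bh)=f-\tfrac12\Lambda_1h-\tfrac12\Lambda_2h+o(1).
\]

The tensors $\frac12\Lambda_1h$ range over a fixed precompact subset of $C^{0,\alpha}$. To any given accuracy, they are approximated by finitely many smooth compactly supported tensors on $X$. Since $g$ is unobstructed, each of these equals $L_gz_1$ for a smooth variation $z_1$ on $X$. These finitely many variations remain bounded in the new compactification, because $\rho\le C\sigma$ and $\rho^{-2}k=\sigma^{-2}(\varrho^{-2}k)$. Cut them off by a function of $t/T$ over $T/2\le t\le T$. By \eqref{comm}, the error is $O(1/T)$.

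The tensor $\frac12\Lambda_2h$ can be regarded as a tensor on the wormhole over the closed manifold $N$. It is uniformly bounded in $C^{2,\alpha}$. To any given accuracy in $C^{0,\alpha}$, it can therefore be replaced by a mollification with uniform bounds in every $C^l$. Apply Proposition \ref{solve} to the mollification. Cut off the resulting variation over $3T\le t\le4T$, so that it becomes a variation of $G^T$. The error is again $O(1/T)$.

For large $T$ we have thus found a smooth variation $z'$ of uniformly bounded norm such that $Lz'$ is within $1/8$ of $\frac12\Lambda h$. For fixed $T$, the tensors $\Lambda h$ form a precompact subset of $C^{0,\alpha}_\delta$. Hence finitely many $z'$ suffice if we replace $1/8$ by $1/4$. Let $\mathcal Z_T$ be their span. Every $f$ in the unit ball is then attained, up to an error $1/2$, by a pair of uniformly bounded norm. Iterating and summing a geometric series proves the lemma.
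\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
Let $\bar G$ be the smooth metric which appears in \eqref{cc} for $G^T$. For a small variation $z=(k,h,\omega)$, let $k^\sharp$ be $k$ with its indices raised by $\bar G$, and put
\[
g_z=G^T+\sigma^{-2}\big((\bar G^{-1}-k^\sharp)^{-1}-\bar G\big)+h,\qquad\Phi(z)=E(g_z)+D_{g_z}\omega .
\]
The condition on $k$ ensures that $|d\sigma|=1$ on the boundary for the new compactified metric. By \eqref{conf}, $\Phi$ is a smooth map into $C^{0,\alpha}_\delta$. Its second derivative is uniformly bounded on a ball of fixed radius, and its derivative at $0$ is $L$.

Restrict $\Phi$ to the variations $z=(0,h,Bh)+z'$ of Lemma \ref{inverse}. By that lemma and \eqref{error}, the Newton iteration with the fixed linear map $L$ converges for large $T$. It gives a zero of $\Phi$ whose norm tends to $0$ as $T\to\infty$, and the derivative of the restricted map is still surjective there. Let $g'$ be the corresponding metric. It satisfies \eqref{close} when $T$ is large.

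The variation $z'$ is smooth, and $\Phi=0$ is an elliptic equation for $h$. Hence $h\in C^\infty_\delta$ by Schauder estimates, and $g'$ is conformally compact. Applying $B_{g'}$ to $\Phi=0$ gives $\nabla^*\nabla\omega=\Ric(\omega)$. Since $\Ric(g')<0$ and $|\omega|\to0$ at infinity, the maximum principle gives $\omega=0$. Thus $E(g')=0$.

As $\omega=0$, the derivative of $\Phi$ at the solution has the form $L_{g'}$ applied to a variation of $g'$. It is surjective on $C^{2,\alpha}_\delta\oplus\mathcal Z_T$. If the right-hand side is smooth and compactly supported, the preimage is smooth, again by ellipticity in $h$. Hence $g'$ is unobstructed.
\end{proof}

\section{Handles and exhaustions}\label{top}

In this section we show that the pieces of Theorem \ref{glue} produce all handles up to stabilization, and then pass to the limit. Corners are smoothed without further mention.

\subsection{Handles}

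\begin{lemma}\label{arcs}
Let $Y^{n+1}$ be compact, and let $K$ be a compact subset of its interior. Consider finitely many disjoint properly embedded arcs, each homotopic into $\partial Y$ within $Y\setminus K$, relative to its endpoints. Then the complement of thin open tubes around the arcs is diffeomorphic to a stabilization of $Y$, by a diffeomorphism which is the identity near $K$.
\end{lemma}
\begin{proof}
The arcs are properly homotopic in $Y\setminus K$ to standard arcs in disjoint small half-balls at the boundary. Since $\dim Y\ge4$, a generic homotopy of one-manifolds is an isotopy, and this isotopy extends to $Y$. Finally, the complement of a tube around a diameter of $B^{n+1}$ is $S^{n-1}\times B^2$.
\end{proof}

\begin{proposition}\label{handles}
Let $X,g,K,\varepsilon$ be as in Theorem \ref{glue}. Let $Y$ be obtained from $X$ by attaching finitely many handles of indices $1,\dots,n$. Then some stabilization of $Y$ carries an unobstructed conformally compact Einstein metric satisfying \eqref{close}.
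\end{proposition}
\begin{proof}
Stabilizing summands can be slid along the boundary, away from the attaching region of the next handle. Also, a stabilization of a stabilization is a stabilization. Hence, for any given range of indices, it suffices to treat one handle $\mathcal H=B^k\times B^{n+1-k}$.

If $k=n-1$, we apply Theorem \ref{glue}(1) with $\Sigma=B^{n-1}$.

If $k<n-1$, remove a tube around a diameter from $B^{n+1-k}$. What remains is $S^{n-1-k}\times B^2$. Thus $\mathcal H$ contains $\Sigma\times B^2$ with $\Sigma=B^k\times S^{n-1-k}$, and we attach this piece by Theorem \ref{glue}(1). The rest of $\mathcal H$ is an $n$-handle $(B^k\times B^{n-k})\times B^1$. Its cocore is a diameter of $\{0\}\times B^{n+1-k}$, which is homotopic into $\partial Y$ within $\mathcal H$. By Lemma \ref{arcs}, $X\cup(\Sigma\times B^2)$ is a stabilization of $Y$. This proves the proposition for any number of handles of index at most $n-1$.

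Now let $k=n$, so that $\mathcal H=B^n\times[-1,1]$. Take $N$ from Theorem \ref{glue}(2). Since $N$ embeds in $\R^{n+1}$, we can embed $N^\circ$ in $\mathcal H$ as the connected sum of the core $B^n\times\{0\}$ with a small copy of $N$. This hypersurface separates $\mathcal H$ into two components, each containing one of the faces $B^n\times\{\pm1\}$. Let $X_1$ be the union of $X$ with a thin neighborhood $N^\circ\times B^1$. By Theorem \ref{glue}(2), $X_1$ carries a metric of the required kind.

Let $Y'$ be $Y$ with an exterior collar added, and let $U$ be the closure of $Y'\setminus X_1$. Every component of $U$ meets both $\partial X_1$ and $\partial Y'$. Hence $Y'$ is obtained from $X_1$ by attaching handles of indices $1,\dots,n$, in order of increasing index. Let $X_2$ be the union of $X_1$ with the handles of index at most $n-1$. By the cases already proved, a stabilization of $X_2$ carries a metric of the required kind.

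The manifold $X_2$ is the complement in $Y'$ of tubes around the cocores of the $n$-handles. These cocores are arcs in $U$ with endpoints on $\partial Y'$. An arc in $U$ cannot cross $N^\circ$. So whenever it enters $\mathcal H$ through one of the two faces, it leaves through the same face. Since $\mathcal H$ is simply connected, such an excursion can be pushed into that face within $\mathcal H$. The whole arc can then be pushed through the collar into $\partial Y'$. By Lemma \ref{arcs}, $X_2$ is a stabilization of $Y'\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cce}]
A compact connected manifold with nonempty boundary is obtained from a ball by attaching handles of indices $1,\dots,n$. Apply Lemma \ref{ball} and Proposition \ref{handles}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an exhaustion $L_1\subset L_2\subset\cdots$ of $M$ by compact sets. We construct compact connected domains $X_j\subset M$ with unobstructed conformally compact Einstein metrics $g_j$, such that $M\setminus\operatorname{int}X_j$ has no compact component. Let $X_1$ be a ball with the hyperbolic metric, and fix a point $o$ in its interior.

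Suppose that $(X_j,g_j)$ is given. Choose a compact domain $K_j\subset\operatorname{int}X_j$ which contains the closed $g_j$-ball of radius $j$ about $o$, and also $X_{j-1}$ if $j>1$. Choose a compact connected domain $Y$ which contains $X_j\cup L_j$ in its interior, and such that $M\setminus\operatorname{int}Y$ has no compact component. Each component of $Y\setminus\operatorname{int}X_j$ meets both $\partial X_j$ and $\partial Y$. Thus $Y$ is obtained from $X_j$ by adding a collar and handles of indices $1,\dots,n$.

Proposition \ref{handles} gives a metric $g_{j+1}$ on a stabilization of $Y$. We realize this stabilization as a domain $X_{j+1}\subset M$ by attaching trivial $(n-1)$-handles in small half-balls just outside $Y$. These handles have codimension two, so they create no new component of the complement. We choose $\varepsilon$ in \eqref{close} so small that
\begin{gather*}
\|g_{j+1}-g_j\|_{C^{2,\alpha}(K_j)}\le2^{-j},\qquad g_{j+1}\ge(1-4^{-j})g_j\ \text{ on }K_j,\\
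\sup|\Rm(g_{j+1})|\le\max\big(\sup|\Rm(g_j)|,C_n'\big)+2^{-j},
\end{gather*}
where the first norm is taken with respect to a fixed background metric on $M$.

The sets $K_j$ increase and exhaust $M$. Hence the $g_j$ converge in $C^{2,\alpha}_{\rm loc}$ to a metric $g$ on $M$ with $\Ric(g)=-ng$, whose curvature is bounded in terms of $n$. On $K_j$ we have $g\ge\frac14g_j$. So every path from $o$ which leaves $K_j$ has $g$-length at least $j/2$, and $g$ is complete.

By DeTurck and Kazdan \cite{DK}, $g$ is real analytic in harmonic coordinates. These coordinates define a smooth structure which is $C^2$-compatible with the given one, and is therefore diffeomorphic to it. Pulling back by such a diffeomorphism gives a smooth complete Einstein metric on $M$.
\end{proof}

\end{document}
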